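\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\msp}{\mathsf{p}}
\newcommand{\msq}{\mathsf{q}}
\newcommand{\mfa}{\mathfrak{a}}

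\title[K-stability of general prime Fano 3-folds]{K-stability of general prime Fano 3-folds \\ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14J30, 32Q20}

\begin{document}

\begin{abstract}
Let $X$ be a prime Fano 3-fold with terminal quotient singularities of index at most $r$ and with a normal anticanonical divisor.
We prove that a general deformation of $X$ is K-stable if $(-K_X)^3 \le 15/r - 1/3$.
The proof uses neither equations nor a classification.
As one application, a general member of each of the 69 families of Pfaffian Fano 3-folds is K-stable.
The degree bound is automatic when a very general deformation of $X$ is birationally rigid, which gives a generic form of the conjecture of Kim, Okada and Won in every codimension.
We also give a birationally superrigid Fano 3-fold with alpha invariant less than $1/2$.
\end{abstract}

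\maketitle
\tableofcontents

\section{Introduction}

We work over $\mbC$.

\subsection{K-stability, birational rigidity, and a conjecture}

A K-stable Fano variety carries a K\"ahler--Einstein metric (KE metric) \cite{LXZ22}.
The Calabi problem asks whether a general member of a given family of Fano varieties has such a metric.
It is solved for smooth Fano 3-folds in \cite{Calabi}.
The Fano 3-folds produced by the minimal model program have terminal singularities, and their families are far more numerous and are not classified.
Among them, the \emph{prime} ones are those with $\Cl (X) = \mbZ K_X$.
They are sorted by the codimension of the embedding into a weighted projective space given by the anticanonical ring.

Much of the work on their K-stability has been guided by the following.

\begin{Conj}[{\cite[Conjecture 1.9]{KOW18}, cf.\ \cite{OO13}}] \label{conj}
Birational rigidity of a Fano variety implies its K-stability.
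\end{Conj}

Kim, Okada and Won \cite{KOW23} proved it for birationally superrigid quasi-smooth 3-fold hypersurfaces.
They asked what happens in codimensions $2$ and $3$, and in codimension $4$ or more \cite[\S 7.1]{KOW23}.

\subsection{Known results}

In codimension $1$ there are 95 families of quasi-smooth prime Fano 3-folds.
General members are K-stable by Cheltsov \cite{Che09}, birationally superrigid members by \cite{KOW23}, and all members by Campo and Okada \cite{CO}.
In codimension $2$ there are 85 families.
Okada \cite{Oka26} treated the birationally rigid ones, and Morita \cite{Mor26} completed the proof that all quasi-smooth members are K-stable.
Smooth prime Fano 3-folds of degree at most $16$ are K-stable by Abban and Zhuang \cite{AZ23}.

Less is known for singular Fano 3-folds which are not complete intersections.
Of the 69 Pfaffian families in codimension $3$, general members of the three birationally rigid ones are treated in \cite{KOW18}.
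Hundreds of families have been constructed in codimension $4$ \cite{BKR12}, and from there on no classification is available.
All the results above on singular 3-folds use defining equations.

\subsection{Main results}

An \emph{elephant} of $X$ is a member of $\left|-K_X\right|$.
We call $X$ \emph{quasi-smooth} if it has only quotient singularities, and we write $r = r_X$ for their largest index, with $r = 1$ if $X$ is smooth.
We consider the condition
\begin{equation} \label{eq:bound}
(-K_X)^3 \le \frac{15}{r} - \frac{1}{3}.
\end{equation}
For comparison, K-semistability forces $(-K_X)^3 \le 64/r$ by \cite{Liu18}.

\begin{Thm}[Main Theorem] \label{mainthm}
Let $X$ be a quasi-smooth prime Fano $3$-fold satisfying \eqref{eq:bound}.
\begin{enumerate}
\item If $X$ has a quasi-smooth elephant of Picard number $1$, then $X$ is K-stable.
\item If $X$ has a normal elephant, then a general deformation of $X$ is K-stable and admits a KE metric.
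\end{enumerate}
\end{Thm}

There is no restriction on the codimension, and $\left|-K_X\right|$ may consist of a single divisor.
Condition \eqref{eq:bound} depends only on the degree and the basket.
In the presence of a normal elephant we have $r \le 20$, so \eqref{eq:bound} holds whenever $(-K_X)^3 \le 5/12$.
It also holds if $(-K_X)^3 \le 1$ and $r \le 11$, or if $(-K_X)^3 \le 7$ and $r = 2$.
The theorem settles the Calabi problem for the Pfaffian families.

\begin{Cor} \label{cor:Pf}
A general member of each of the $69$ families of Pfaffian Fano $3$-folds of index $1$ is K-stable and admits a KE metric.
\end{Cor}

For birationally rigid 3-folds no assumption on the degree is needed.

\begin{Thm} \label{thm:BR}
Let $X$ be a quasi-smooth prime Fano $3$-fold.
\begin{enumerate}
\item If $X$ is birationally rigid and has a quasi-smooth elephant of Picard number $1$, then $X$ is K-stable.
\item If $X$ has a normal elephant and a very general deformation of $X$ is birationally rigid, then a general deformation of $X$ is K-stable.
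\end{enumerate}
\end{Thm}

The approach of \cite{KOW23} rests on the theorem of Stibitz and Zhuang \cite{SZ19} that a birationally superrigid Fano variety with $\alpha (X) \ge 1/2$ is K-stable.
Whether this inequality always holds is asked in \cite[\S 7.2]{KOW23} and \cite{CSZ}.
It fails already in dimension $3$.

\begin{Prop} \label{prop:alpha}
The hypersurface
\[
X = \big( x (w^2 - y^{20}) + t^3 + z^7 + x^{21} = 0 \big) \subset \mbP (1,1,3,7,10)_{x,y,z,t,w}
\]
is a birationally superrigid prime Fano $3$-fold with $\alpha (X) \le 10/21$.
\end{Prop}

\subsection{The method and related work}

Abban and Zhuang \cite{AZ23} estimate the delta invariant of a smooth Fano 3-fold at a point by means of a K3 section through that point, chosen of Picard number $1$ where possible.
We follow this idea at the points of an elephant $S$.
The difficulty is that $S$ need not move, so there may be no useful surface through a point of $X \setminus S$.

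The main new step excludes a destabilizing divisor $E$ over such a point.
Let $Y \to X$ be the extraction of $E$.
Every curve meets $S$, and so has degree at least $1/r$ unless it lies on $S$.
Together with two vanishing theorems, this produces a nef divisor $N$ on $Y$.
Intersecting with $N$ bounds the expected vanishing order along $E$ in terms of the pseudoeffective threshold.
That threshold is then bounded by adjunction on the surface which computes it.

Section~\ref{sec:prelim} contains preliminaries.
Sections~\ref{sec:on} and \ref{sec:off} treat points on and off the elephant, and the latter ends with the proof of Theorem~\ref{mainthm}.
The remaining results are proved in Section~\ref{sec:further}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Basic definitions}

A \emph{Fano $3$-fold} is a normal projective $\mbQ$-factorial 3-fold with terminal singularities and ample anticanonical divisor.
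One of Picard number $1$ is \emph{birationally rigid} if every Mori fiber space birational to it is isomorphic to it.
It is \emph{birationally superrigid} if, in addition, all its birational self-maps are biregular.
For a quasi-smooth Fano 3-fold $X$ we set
\[
A = -K_X, \qquad V = r (A^3).
\]
Thus \eqref{eq:bound} reads $V \le 15 - r/3$.
Pullbacks and restrictions of $A$ are again denoted by $A$.

\begin{Def}
An elephant $S$ of a quasi-smooth Fano 3-fold $X$ is \emph{quasi-smooth} if its preimage in the local index one cover of each point of $X$ is smooth.
\end{Def}

Such an $S$ is a K3 surface with Du Val singularities, the pair $(X,S)$ is plt, and $(K_X+S)|_S = K_S \sim 0$.
Near a point of index $n$ we can choose coordinates so that $X$ is of type $\frac{1}{n}(1,b,n-b)$ and $S$ is the first coordinate plane.
Hence $S$ has an $A_{n-1}$ point there, and $A$ generates its local class group $\mbZ/n$.
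It follows that $r \le 20$ and that $X \setminus S$ is a smooth affine variety.

A \emph{general} (resp.\ \emph{very general}) \emph{deformation} of $X$ is a general (resp.\ very general) fiber of an algebraic family over an irreducible base which is versal at $X$.

\subsection{Delta invariants}

Let $Z$ be a klt projective variety, $L$ an ample $\mbQ$-divisor on $Z$, and $E$ a prime divisor over $Z$.
We denote by $\ell (E)$ the log discrepancy, and we set
\[
\tau (L;E) = \sup \{\, u \mid \vol (L - uE) > 0 \,\}, \qquad
\sigma (L;E) = \frac{1}{\vol (L)} \int_0^{\infty} \vol (L - uE) \, du .
\]
For $\msp \in Z$, let $\delta_{\msp} (Z;L)$ be the infimum of $\ell (E)/\sigma (L;E)$ over all $E$ whose center contains $\msp$.
We use the following results, in which $X$ is a Fano 3-fold and $\delta (X) = \inf_{\msp} \delta_{\msp} (X;A)$.

\begin{Thm} \label{thm:known}
\begin{enumerate}
\item \cite{LXZ22, BL22} $X$ is K-stable if and only if $\delta (X) > 1$. This condition is Zariski open in $\mbQ$-Gorenstein families.
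\item \cite{LXZ22, BLX22} If $\delta (X) \le 1$, then $\delta (X)$ is computed by a prime divisor which is an lc place of an lc pair $(X,\Theta)$ with $0 \le \Theta \sim_{\mbQ} A$.
\item \cite{Fuj19} We have $\sigma (A;E) \le \frac{3}{4} \tau (A;E)$ for every $E$ over $X$.
\item \cite[Theorem 3.2]{AZ22}, \cite[Lemma 4.1]{CFST} If $X$ is quasi-smooth, $S$ is a quasi-smooth elephant and $\msp \in S$, then
$\delta_{\msp} (X;A) \ge \min \{ 4, \frac{4}{3} \delta_{\msp} (S;A) \}$.
\end{enumerate}
\end{Thm}

\subsection{Multiplicities and differents}

\begin{Lem}[\cite{dFEM}] \label{lem:dFEM}
Let $\msp$ be a quotient surface singularity of order $n \ge 1$, and let $\mfa$ be an ideal cosupported at $\msp$, with multiplicity $e (\mfa)$.
Then $e (\mfa) \lct (\mfa)^2 \ge 4/n$.
\end{Lem}

The case $n > 1$ follows from the smooth case by pulling back to $\mbC^2$.

On normal surfaces we use Mumford's intersection numbers.

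\begin{Lem}[{\cite[\S\S 3.3, 4.1]{Kol13}}] \label{lem:diff}
Let $C$ be an irreducible curve on a normal projective surface $T$, with normalization $C^{\nu}$.
Let $\Theta$ be an effective divisor not containing $C$.
Then
\[
(K_T + C + \Theta) \cdot C = 2 g (C^{\nu}) - 2 + \deg \Diff (\Theta),
\]
where $\Diff (\Theta)$ is an effective $\mbQ$-divisor on $C^{\nu}$.
Its coefficient at a point is at least $1$, unless $(T, C + \Theta)$ is plt at the image of that point.
If $(T,C)$ is plt at a point of $C$, then $T$ has there a cyclic quotient singularity of some order $n \ge 1$, and the coefficient of $\Diff (0)$ is $1 - 1/n$.
\end{Lem}

\subsection{Elephants of Picard number one}

The next two lemmas are orbifold versions of the Lefschetz theorem and of an argument of Beauville \cite{Bea04}; see also \cite{Tak06}.
Let $\mathcal{X}$ and $\mathcal{S}$ be the smooth orbifolds associated with $X$ and $S$.
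The exponential sequence gives $\Cl (X) \cong H^2 (\mathcal{X}, \mbZ)$.

\begin{Lem} \label{lem:Cl}
Let $X$ be a quasi-smooth prime Fano $3$-fold and $S$ a quasi-smooth elephant of Picard number $1$.
Then every curve on $S$ is numerically equivalent to $mA$ for a positive integer $m$.
\end{Lem}

\begin{proof}
Set $U = X \setminus S$.
The cokernel of $H^2 (\mathcal{X}, \mbZ) \to H^2 (\mathcal{S}, \mbZ)$ embeds into $H^3_c (U, \mbZ) \cong H_3 (U, \mbZ)$.
This group is torsion free, because $U$ has the homotopy type of a CW complex of dimension $3$.
The class of a curve is torsion in the cokernel, so it comes from $H^2 (\mathcal{X}, \mbZ) = \mbZ A$.
\end{proof}

\begin{Lem} \label{lem:def}
Let $X$ be a quasi-smooth prime Fano $3$-fold with a normal elephant, and consider a family which is versal at $X$.
The fibers near $X$ are quasi-smooth and prime, with the same degree and basket as $X$.
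Those among them with a quasi-smooth elephant of Picard number $1$ do not all lie over a countable union of proper closed subvarieties of the base.
\end{Lem}

\begin{proof}
Isolated quotient singularities of dimension $3$ are rigid.
Hence the family of orbifolds is topologically trivial near $X$, which gives the first assertion.

By Sano's theorem \cite{San17}, a Fano 3-fold together with an elephant with isolated singularities deforms to a pair in which the 3-fold is quasi-smooth and the elephant has only Du Val points, all at singular points of the 3-fold.
Such a pair is canonical.
So at a point of index $n$ the elephant has order $1/n$ along the Kawamata blowup, and it is quasi-smooth.
By openness of versality we may therefore assume that $X$ has a quasi-smooth elephant $S$.

We use Hodge theory on orbifolds \cite{Ste77}.
Since $K_X + S \sim 0$, we have $T_{\mathcal{X}} (-\log \mathcal{S}) \cong \Omega^2_{\mathcal{X}} (\log \mathcal{S})$.
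The second cohomology of this sheaf is a subquotient of $H^4 (X \setminus S, \mbC) = 0$.
Thus the Kuranishi space of the pair is smooth.
It is smooth over that of $X$, because $H^1 (S, \mcO_S (A)) = 0$.
There is an exact sequence
\[
0 \to \Omega^2_{\mathcal{X}} \to T_{\mathcal{X}} (-\log \mathcal{S}) \to T_{\mathcal{S}} \to 0,
\]
and $h^2 (\Omega^2_{\mathcal{X}}) = b_2 (X) = 1$.
So the image of the Kodaira--Spencer map in $H^1 (T_{\mathcal{S}}) \cong H^{1,1} (S)$ has codimension at most $1$.
A rational class which stays of type $(1,1)$ over the whole Kuranishi space is orthogonal to this image.
Since $A$ is one such class, all of them are multiples of $A$.
Hence the elephant has Picard number $1$ outside a countable union of proper analytic subsets of the Kuranishi space of the pair, and the lemma follows.
\end{proof}

\subsection{Numerics}

We define real numbers $c > 1$ and $\theta$ by
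\begin{equation} \label{eq:c}
c (c-1) = \frac{V + r + 1}{4}, \qquad \theta = c + \frac{V}{4c}.
\end{equation}
Note that $c > \sqrt{V}/2$.

\begin{Lem} \label{lem:num}
If \eqref{eq:bound} holds, then $\theta < 4$.
\end{Lem}

\begin{proof}
Set $w = 2c - 1 = \sqrt{V + r + 2}$.
Then $\theta = w - (r+1)/(2(w+1))$, so we must show that
\begin{equation} \label{eq:w}
2 (w-4)(w+1) < r + 1.
\end{equation}
If $r = 1$, then $V$ is an integer, so $V \le 14$ and $w \le \sqrt{17}$, and \eqref{eq:w} holds.
If $r \ge 2$ and $w \le 6 - \sqrt{3}$, then the left-hand side is less than $3$.

Suppose $w > 6 - \sqrt{3}$.
By \eqref{eq:bound} we have $r < 45$ and $w^2 \le 17 + 2r/3$.
In particular $w < 7$, so $w^2 - 12 w + 33 < 0$.
This gives $2 (w-4)(w+1) < (3w^2 - 49)/2 \le r + 1$.
\end{proof}

\section{Points on the elephant} \label{sec:on}

In Sections~\ref{sec:on} and \ref{sec:off}, $X$ is a quasi-smooth prime Fano 3-fold and $S$ is a quasi-smooth elephant of Picard number $1$.
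This section proves the following.

\begin{Prop} \label{prop:on}
We have $\delta_{\msp} (X;A) \ge 4/\theta$ for every $\msp \in S$.
\end{Prop}

Let $G$ be a prime divisor over $S$ whose center is a point.
Since $S$ has rational singularities, there is a birational morphism $\pi \colon S' \to S$ from a $\mbQ$-factorial projective surface whose only exceptional curve is $G$.
We set $\ell = \ell (G)$, $\tau = \tau (A;G)$, $\kappa = -(G^2)$ and $Q = (A^3)/\kappa$.
Part (1) below is a standard computation (cf.\ \cite{AZ23}).

\begin{Lem} \label{lem:surf}
\begin{enumerate}
\item We have $\tau \ge \sqrt{Q}$, the divisor $A - uG$ is nef for $0 \le u \le Q/\tau$, and $3 \sigma (A;G) = \tau + Q/\tau$.
\item Either $\tau = \sqrt{Q}$ or $\kappa \tau (\tau - \ell) \le (A^3) + 1$.
\item We have $\kappa \ell^2 \ge 4/r$.
\end{enumerate}
\end{Lem}

\begin{proof}
On $S'$ we have $(A - uG)^2 = \kappa (Q - u^2)$, so $\tau \ge \sqrt{Q}$.
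The pseudoeffective cone of $S'$ is spanned by $G$ and $A - \tau G$.
By duality the nef cone is spanned by $A$ and $A - \varepsilon G$, where $\varepsilon = Q/\tau$.
For $\varepsilon < u \le \tau$, the positive part of $A - uG$ is $\frac{\tau - u}{\tau - \varepsilon} (A - \varepsilon G)$.
Integration gives (1).

Suppose $\tau > \sqrt{Q}$.
Then $A - \tau G$ has negative square, so there is an irreducible curve $\Delta \equiv m (A - \tau G)$.
Here $m$ is a positive integer by Lemma~\ref{lem:Cl}.
The curve $\Delta$ meets $G$, and $K_{S'} + G \equiv \ell G$.
By Lemma~\ref{lem:diff},
\[
-1 \le (K_{S'} + G + \Delta) \cdot \Delta = m^2 \big( (A^3) - \kappa \tau (\tau - \ell/m) \big),
\]
which implies (2).

For divisible $j$, the ideal $\pi_* \mcO_{S'} (-jG)$ has multiplicity $j^2 \kappa$ and log canonical threshold at most $\ell/j$.
So (3) follows from Lemma~\ref{lem:dFEM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:on}]
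Let $G$ be as above.
By Lemma~\ref{lem:surf}, we have $Q \le V \ell^2/4$, and either $\tau = \sqrt{Q}$ or $\tau (\tau - \ell) \le (V + r) \ell^2/4$.
In both cases $\tau \le c \ell$ by \eqref{eq:c}.
The function $s + Q/s$ increases for $s \ge \sqrt{Q}$, so
\[
3 \sigma (A;G) \le c \ell + \frac{Q}{c \ell} \le \theta \ell .
\]
For a curve $G \equiv mA$ on $S$, we have $\ell (G) = 1$ and $3 \sigma (A;G) = 1/m \le \theta$.
Hence $\delta_{\msp} (S;A) \ge 3/\theta$, and we apply Theorem~\ref{thm:known}(4).
\end{proof}

\section{Points off the elephant} \label{sec:off}

This section proves the following.

\begin{Prop} \label{prop:off}
Assume $\theta < 4$.
Let $E$ be an lc place of an lc pair $(X,\Theta)$ with $0 \le \Theta \sim_{\mbQ} A$, and suppose that its center is a point $\msp \notin S$.
Then $\sigma (A;E) < \ell (E)$.
\end{Prop}

\subsection{Setting}

We write $\ell$, $\tau$, $\sigma$ for $\ell (E)$, $\tau (A;E)$, $\sigma (A;E)$, and we assume for a contradiction that $\sigma \ge \ell$.
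By \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}, there is a birational morphism $\pi \colon Y \to X$ with exceptional locus $E$ such that $Y$ is a $\mbQ$-factorial Mori dream space of Picard number $2$.
The divisor $-E$ is $\pi$-ample, so $(E^3) > 0$.
We regard $S$ as a divisor on $Y$, disjoint from $E$.

The point $\msp$ is smooth.
Let $\mathfrak{m}$ be its maximal ideal, and set
\[
a = \ord_E (\mathfrak{m}), \quad \varepsilon = \frac{a}{r}, \quad N = A - \varepsilon E, \quad \kappa = \varepsilon (E^3), \quad Q = \frac{(A^3)}{\kappa}.
\]
Since $\lct (\mathfrak{m}) = 3$, we have $\ell \ge 3a$.
By Theorem~\ref{thm:known}(3),
\begin{equation} \label{eq:tau}
\tau \ge \tfrac{4}{3} \ell \ge \ell + a.
\end{equation}
Let $\eta$ be the largest number such that $A - \eta E$ is movable.
If $\eta < \tau$, there is a prime divisor $D \sim dA$ on $X$ whose proper transform satisfies $D_Y \sim_{\mbQ} d (A - \tau E)$.
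The movable part of $A - uE$ is
\begin{equation} \label{eq:mov}
M_u =
\begin{cases}
A - uE, & \text{if $0 \le u \le \eta$}, \\
\frac{\tau - u}{\tau - \eta} (A - \eta E), & \text{if $\eta < u \le \tau$}.
\end{cases}
\end{equation}
The use of the threshold $\eta$ in K-stability goes back to \cite{SZ19}.

The next inequality is in the spirit of Demailly and Pham \cite{DP14}.

\begin{Lem} \label{lem:kappa}
We have $\kappa (\ell - a)^2 \ge 4/r$.
\end{Lem}

\begin{proof}
Let $H$ be a general smooth surface germ through $\msp$, so that $\pi^* H = H_Y + aE$.
Let $\mfa = \pi_* \mcO_Y (-jE)$ for divisible $j$.
Then $e (\mfa|_H) = - j^2 (E^2 \cdot H_Y) = j^2 a (E^3)$.
The log discrepancy of $(X, H + \lambda \mfa)$ along $E$ is $\ell - a - \lambda j$.
By inversion of adjunction, $\lct (\mfa|_H) \le (\ell - a)/j$.
Lemma~\ref{lem:dFEM} now gives $a (E^3) (\ell - a)^2 \ge 4$.
\end{proof}

\subsection{A nef divisor}

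\begin{Lem} \label{lem:nef}
The divisor $N$ is nef.
\end{Lem}

\begin{proof}
Suppose not.
Then $N \cdot R < 0$, where $R$ is the extremal ray of $Y$ not contracted by $\pi$.
In particular $E \cdot R > 0$.
Take an effective $\mbQ$-divisor $B \sim_{\mbQ} A$ with $\ord_E (B) = \tau$.
Since $\tau > \varepsilon$, its proper transform $B_Y$ is negative on $R$, so the contraction $\varphi$ of $R$ is birational.
Every surface on $Y$ other than $E$ contains a curve lying on $S$, and such a curve is disjoint from $E$.
Hence the fibers of $\varphi$ have dimension at most $1$.

Let $\Gamma$ be an irreducible curve spanning $R$.
The curve $\pi (\Gamma)$ passes through $\msp$, so it does not lie on $S$, and $A \cdot \Gamma = S \cdot \Gamma \ge 1/r$.
It is therefore enough to prove
\begin{equation} \label{eq:aE}
a (E \cdot \Gamma) \le 1,
\end{equation}
which gives the contradiction $N \cdot \Gamma \ge 0$.
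If $\pi (\Gamma)$ is smooth at $\msp$, then \eqref{eq:aE} follows by intersecting with a general smooth surface germ through $\msp$.
We assume that $\pi (\Gamma)$ is singular.

Let $\lambda < 1$ be a rational number close to $1$.
Since $X$ is prime, the coefficients of $B$ are at most $1$.
So the scheme $Z$ defined by the multiplier ideal $\mcJ (X, \lambda B)$ has dimension at most $1$.
Nadel vanishing gives $H^1 (\mcO_Z) = 0$, hence every irreducible curve in $Z$ is isomorphic to $\mbP^1$.
It follows that $\pi (\Gamma) \not\subset Z$.

Consider $\mcJ = \mcJ (Y, aE + \lambda B_Y)$.
It is contained in $\mcO_Y (-aE)$, and it is trivial at the generic point of $\Gamma$.
By \eqref{eq:tau}, the divisor
\[
- (K_Y + aE + \lambda B_Y) \equiv (1 - \lambda) A + (\lambda \tau - \ell - a + 1) E
\]
is $\varphi$-ample, so $R^1 \varphi_* \mcJ = 0$.
The functor $R^2 \varphi_*$ vanishes on coherent sheaves, and therefore $H^1 (\Gamma, \mcJ \mcO_{\Gamma}) = 0$.
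This implies that $\Gamma \cong \mbP^1$ and that $\mcO_{\Gamma}/\mcJ \mcO_{\Gamma}$ has length at most $1$.
On the other hand, at each point $\msq \in E \cap \Gamma$, a local section of $\mcO_Y (-aE)$ vanishes on $\Gamma$ to order at least $a (E \cdot \Gamma)_{\msq}$.
This proves \eqref{eq:aE}.
\end{proof}

\subsection{The expected vanishing order}

\begin{Lem} \label{lem:sigma}
We have $\eta^2 \le Q$, and $4 \sigma \le \varepsilon + s + Q/s$ for every $s \ge \tau$.
\end{Lem}

\begin{proof}
Since $Y$ is a Mori dream space, there is a resolution $p \colon W \to Y$ on which $p^* (A - uE)$ has a Zariski decomposition $P_u + Z_u$, with $P_u$ nef, for all $0 \le u \le \tau$.
Set $g (u) = \vol (A - uE) = (P_u^3)$.
By \cite{BFJ09}, we have $P_u^2 \cdot Z_u = 0$ and $g' (u) = -3 P_u^2 \cdot p^* E$ for $0 < u < \tau$.
Writing $N = (A - uE) + (u - \varepsilon) E$ and integrating by parts, we get
\begin{equation} \label{eq:int}
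\int_0^{\tau} (P_u^2 \cdot p^* N) \, du = \int_0^{\tau} \Big( g (u) - \frac{u - \varepsilon}{3} g' (u) \Big) du = \frac{(A^3)}{3} (4 \sigma - \varepsilon).
\end{equation}
The divisor $Z'_u = p^* M_u - P_u$ is effective and $p$-exceptional.
Hence $p^* M_u \cdot Z'_u \cdot p^* N = 0$, and Lemma~\ref{lem:nef} gives
\[
M_u^2 \cdot N - P_u^2 \cdot p^* N = P_u \cdot Z'_u \cdot p^* N \ge 0 .
\]
We have $(A - uE)^2 \cdot N = \kappa (Q - u^2)$.
Taking $u = \eta$, we see that $\eta^2 \le Q$.
Integrating $M_u^2 \cdot N$ by means of \eqref{eq:mov} and comparing with \eqref{eq:int}, we obtain
\[
4 \sigma - \varepsilon \le 2 \eta + \tau \Big( 1 - \frac{\eta^2}{Q} \Big) \le 2 \eta + s \Big( 1 - \frac{\eta^2}{Q} \Big) \le s + \frac{Q}{s}. \qedhere
\]
\end{proof}

\subsection{The pseudoeffective threshold}

\begin{Lem} \label{lem:tau}
If $\eta < \tau$, then $\kappa \tau (\tau - \ell) \le (A^3) + 1 + 1/r$.
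\end{Lem}

\begin{proof}
We have $K_Y + D_Y + E + S \equiv dA - (d \tau - \ell) E$, so
\[
I := (K_Y + D_Y + E + S) \cdot D_Y \cdot N = d^2 \big( (A^3) - \kappa \tau (\tau - \ell/d) \big).
\]
It suffices to prove that $I \ge -2d$ if $d \ge 2$, and that $I \ge -1 - 1/r$ if $d = 1$.

Let $T$ and $\bar{T}$ be the normalizations of $D$ and $D_Y$, and let $\psi \colon \bar{T} \to T$ be the induced morphism.
Note that $D \ne S$, because $\msp \in D$.
Let $C$ be the reduced preimage of $S$, on $T$ or on $\bar{T}$.
Let $C_E \subset \bar{T}$ be the reduced preimage of $E$, which is the exceptional divisor of $\psi$.
By adjunction,
\[
(K_Y + D_Y + E + S)|_{\bar{T}} = K_{\bar{T}} + \Xi, \qquad \Xi \ge C + C_E .
\]
The inequality follows from Lemma~\ref{lem:diff}, applied on a general hyperplane section of $Y$.
Since $N$ is nef,
\begin{equation} \label{eq:I}
I \ge (K_{\bar{T}} + C + C_E) \cdot N .
\end{equation}

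The first claim is a variant of a known fact on affine surfaces of negative logarithmic Kodaira dimension (cf.\ \cite{Miy01}).

\begin{Claim} \label{cl:1}
If $T$ is not klt at some point $\msq$ over $\msp$, then $I \ge 0$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{cl:1}]
Take a resolution $W \to \bar{T}$ on which the reduced preimages $B'$ of $C$ and $B''$ of $\msq$ have simple normal crossings.
These two curves are connected and disjoint, and $B'$ supports a nef and big divisor.
By \eqref{eq:I}, it is enough to show that $K_W + B' + B''$ is pseudoeffective.

Suppose not, and run the log MMP $W = W_0 \to \cdots \to W_k$, which ends with a Mori fiber space.
Let $B'_i$ and $B''_i$ be the images of $B'$ and $B''$ on $W_i$.
Each $B'_i$ is a connected curve, because $B'$ is not negative definite.

We show by induction that the curve $\Gamma$ contracted by $W_i \to W_{i+1}$ either lies in $B''_i$ or is disjoint from it.
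By the induction hypothesis, $B'_i \cap B''_i = \emptyset$, and near $B''_i$ the map $W_i \dashrightarrow T$ is the contraction of $B''_i$ to $\msq$.
As $W_i$ is klt and $\msq \in T$ is not, $B''_i$ is a curve.
Suppose that $\Gamma$ meets $B''_i$ and does not lie in it.
Then $\Gamma$ is the transform of a curve on $T$.
Since $C$ supports an ample divisor, $\Gamma$ also meets $B'_i$.
So the non-klt locus of the dlt pair $(W_i, B'_i + B''_i)$ is disconnected near $\Gamma$.
This contradicts the connectedness theorem \cite[Theorem 5.48]{KM98}, and the induction is complete.

Thus $B'_k$ and $B''_k$ are disjoint curves, and $B''_k$ is negative definite.
Hence $W_k$ has Picard number $2$ and is ruled over a curve, and $B''_k$ is horizontal.
Then $B'_k$ is horizontal too, since it does not meet $B''_k$.
So $K_{W_k} + B'_k + B''_k$ is nonnegative on a general fiber, a contradiction.
\end{proof}

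We may now assume that $T$ is klt at all points over $\msp$.
Then $K_{\bar{T}} + C_E \ge \psi^* K_T$, and \eqref{eq:I} gives
\[
I \ge \psi^* (K_T + C) \cdot N = (K_T + C) \cdot A .
\]
Write $S|_T = \sum m_i C_i$, where the $C_i$ are the components of $C$.
The $m_i$ are positive integers, because $S$ is Cartier outside a finite set.
We have $\sum m_i (A \cdot C_i) = d (A^3)$, and $A \cdot C_i \ge (A^3)$ by Lemma~\ref{lem:Cl}.
Hence $\sum m_i \le d$.
By Lemma~\ref{lem:diff},
\[
I \ge \sum m_i (K_T + C_i) \cdot C_i \ge -2d .
\]

Finally, let $d = 1$.
Then $S|_T = C$ is irreducible and maps birationally onto the irreducible and reduced curve $\Delta = D|_S$.
The next claim gives $I \ge (K_T + C) \cdot C \ge -1 - 1/r$.

\begin{Claim} \label{cl:2}
If $d = 1$, then the different of $(T,C)$ has degree at least $1 - 1/r$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{cl:2}]
We may assume that $r > 1$ and that the degree is less than $1$.
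By Lemma~\ref{lem:diff}, $T$ has at most one singular point on $C$.
It is a cyclic quotient singularity of some order $n$, and the degree is $1 - 1/n$; we put $n = 1$ if there is no such point.

Let $\msq \in X$ be a point of index $r$, and let $H$ be a general anticanonical divisor on a neighborhood of $\msq$.
The pullback of $H$ to $T$ is an integral Weil divisor, so $(H \cdot \Delta)_{\msq} \in \frac{1}{n} \mbZ$.
On the other hand, each of $H|_S$ and $\Delta$ generates the local class group $\mbZ/r$ of the $A_{r-1}$ point $\msq \in S$.
The local intersection pairing on this group, with values in $\mbQ/\mbZ$, is nondegenerate.
Hence $(H \cdot \Delta)_{\msq}$ has denominator exactly $r$, and $r$ divides $n$.
\end{proof}

This completes the proof of Lemma~\ref{lem:tau}.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Proposition \ref{prop:off}]
Set $v = \ell - a$ and $s = cv + a$.
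By Lemma~\ref{lem:kappa}, we have $1/\kappa \le r v^2/4$ and $Q \le V v^2/4$.

We first show that $\tau \le s$.
If $\eta = \tau$, then $\tau \le \sqrt{Q} \le cv$ by Lemma~\ref{lem:sigma}.
If $\eta < \tau$, then Lemma~\ref{lem:tau} gives
\[
\tau (\tau - \ell) \le \frac{V + r + 1}{4} \, v^2 = c (c-1) v^2 \le s (s - \ell),
\]
and $\tau \le s$ because $s > \ell$.
Lemma~\ref{lem:sigma} now yields
\[
4 \sigma \le \frac{a}{r} + cv + a + \frac{V v^2}{4 (cv + a)} \le 2a + \theta v < 4 \ell .
\]
This contradicts the assumption $\sigma \ge \ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We have $\theta < 4$ by Lemma~\ref{lem:num}.
Let $S$ be an elephant as in (1), and suppose that $X$ is not K-stable.
Take $E$ as in Theorem~\ref{thm:known}(2).
By Proposition~\ref{prop:on}, the center of $E$ is disjoint from the ample divisor $S$, so it is a point.
This contradicts Proposition~\ref{prop:off}, and (1) is proved.
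Assertion (2) follows from (1), Lemma~\ref{lem:def} and the openness of K-stability.
\end{proof}

\section{Further results and discussion} \label{sec:further}

\subsection{Pfaffian Fano 3-folds}

\begin{proof}[Proof of Corollary \ref{cor:Pf}]
A general member $X$ of each family is quasi-smooth and prime, and it has a quasi-smooth elephant (see \cite{ABR02, AO18}).
The family is versal, since the anticanonical ring deforms flatly with $X$ and stays Pfaffian.
It remains to check \eqref{eq:bound}.

Five of the families have degree at most $1/4$ \cite{AO18}, so they satisfy \eqref{eq:bound}.
Each of the other 64 has a Type I center, say of type $\frac{1}{n}(1,a,b)$ with $n = a + b$.
Projection from it gives the numerical data of one of the 85 families of codimension $2$ \cite{ABR02, BZ10}.
That family has the same $h = h^0 (X,A)$ and has degree $d' = (A^3) - 1/(abn)$.
Its basket is obtained by replacing the center with points of indices $a$ and $b$, where index $1$ is omitted.
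Let $r'$ be its largest index.
Then $r = \max \{ n, r' \}$, and $a, b$ are coprime and at most $r'$.
The case $n = 2$ occurs only if $h \ge 3$.
We read $d'$ and $r'$ from \cite[16.7]{IF00}.

\begin{itemize}
\item Suppose $h \le 2$.
Then $d' \le 1/4$; or $d' \le 1/2$ and $r' \le 8$; or $d' \le 1$ and $r' \le 5$.
Since $abn \ge 6$, the pair $((A^3), r)$ is bounded above by $(\frac{5}{12}, 20)$, $(\frac{2}{3}, 15)$ or $(\frac{7}{6}, 9)$, respectively.
\item Suppose $h = 3$.
Then $(d', r')$ is one of $(2,2)$, $(\frac53,3)$, $(\frac43,3)$, $(\frac54,4)$, $(\frac65,5)$, $(\frac45,5)$.
Either $r \le 5$ and $(A^3) \le \frac52$, or $6 \le r = n \le 9$ and $(A^3) \le \frac54 + \frac{1}{30}$.
\item Suppose $h \ge 4$.
Then $(d',r')$ is one of $(\frac83,3)$, $(3,2)$, $(\frac92,2)$, $(6,1)$, and all points of the basket have index $r'$.
So $((A^3), r)$ is one of $(\frac{11}{4},4)$, $(\frac{19}{6},3)$, $(\frac72,2)$, $(\frac{14}{3},3)$, $(5,2)$, $(\frac{13}{2},2)$.
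\end{itemize}
In every case $r ((A^3) + 1/3) \le 15$.
\end{proof}

\subsection{Birational rigidity and K-stability}

\begin{Prop} \label{prop:BR}
Let $X$ be a singular quasi-smooth prime Fano $3$-fold with a quasi-smooth elephant $S$ of Picard number $1$.
If $X$ is birationally rigid, then $V \le 5$.
\end{Prop}

\begin{proof}
Suppose $V > 5$.
Let $Y \to X$ be the Kawamata blowup of a point of type $\frac1r (1,b,r-b)$, with exceptional divisor $F$.
Set $q = b (r-b) \ge r - 1$ and $H = -K_Y = A - \frac1r F$.
Then $\Cl (Y) = \mbZ H \oplus \mbZ F$, and
\[
(H^3) = (A^3) - \frac{1}{rq} > 0, \qquad (H^2 \cdot F) = \frac{1}{q}.
\]

We first show that $H$ is nef.
The proper transform $S'$ of $S$ belongs to $|H|$, so it suffices to show that $H|_{S'} = A - \frac1r G$ is nef, where $G = F|_{S'}$.
Lemma~\ref{lem:surf} applies to $G$ with $\ell = 1$, $\kappa = r/q$ and $Q = Vq/r^2$.
We need $\tau \le \tau_0$, where $\tau_0 = rQ = Vq/r > 1$.
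This is clear if $\tau = \sqrt{Q}$.
Otherwise, since $Vq - r \ge 3r/2$, we have
\[
\tau (\tau - 1) \le \frac{(V + r) q}{r^2} \le \frac{Vq (Vq - r)}{r^2} = \tau_0 (\tau_0 - 1).
\]
Thus $H$ is nef and big.

We claim that $(H^3) \le 2/q$.
Suppose first that the morphism defined by a large multiple of $H$ contracts a prime divisor $D \sim dH - eF$.
The divisor $F$ is positive on the contracted curves and $H|_F$ is ample, so $d \ge 1$ and $D$ is mapped onto a curve.
A component $\Gamma$ of a general fiber lies in the smooth locus of $Y$.
By adjunction, $-e (F \cdot \Gamma) = (K_Y + D) \cdot \Gamma \ge -2$, so $e \le 2$.
Since $H^2 \cdot D = 0$, we get $(H^3) = e/(dq) \le 2/q$.

Suppose next that no divisor is contracted.
Then $Y \to X$ initiates a Sarkisov link.
By rigidity, the link ends with the contraction of a divisor $D \sim dH - eF$ onto a copy of $X$.
Its discrepancy $a'$ is at least $1/r$.
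As $X$ is prime, $H$ and $D$ generate $\Cl (Y)$, so $e = \pm 1$.
The divisor $H + a'D$ on $Y$ is movable and has volume $(A^3)$.
Let $P$ be its nef positive part on a resolution $p \colon W \to Y$.
Since $H$ is semiample, $P - p^* H$ is pseudoeffective, and therefore
\[
(A^3) = (P^3) \ge P \cdot (p^* H)^2 = (H^3) + a' (H^2 \cdot D).
\]
Hence $H^2 \cdot D \le 1/q$, and $d (H^3) = H^2 \cdot D + e/q \le 2/q$.
The claim is proved.

It follows that $V = r (H^3) + 1/q \le (2r+1)/(r-1) \le 5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BR}]
Let $X$ be as in (1).
If $X$ is singular, then \eqref{eq:bound} holds by Proposition~\ref{prop:BR}, because $r \le 20$.
A smooth prime Fano 3-fold of degree greater than $14$ is rational \cite{IP99}, so \eqref{eq:bound} also holds if $X$ is smooth.
Thus (1) follows from Theorem~\ref{mainthm}.
In (2), Lemma~\ref{lem:def} provides a deformation of $X$ to which (1) applies, and we conclude by openness.
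\end{proof}

\subsection{Alpha invariants below $1/2$}

\begin{proof}[Proof of Proposition \ref{prop:alpha}]
By the Jacobian criterion, the singular points of $X$ are the point $\msp_w = (0\!:\!0\!:\!0\!:\!0\!:\!1)$ of type $\frac{1}{10}(1,3,7)$ and the two points $(0\!:\!1\!:\!0\!:\!0\!:\!\pm 1)$.
The latter have local equation $xs + t^3 + z^7 = 0$.
They are terminal, and they are factorial because $t^3 + z^7$ is analytically irreducible.
So the affine cone over $X$ is a hypersurface which is factorial in codimension $3$.
By Grothendieck's theorem it is factorial.
Hence $X$ is a prime Fano 3-fold, with $(A^3) = 1/10$.

The divisor $(x = 0) \in |A|$ has transversal singularity $t^3 + z^7 = 0$ along the curve $(x = z = t = 0)$.
This gives $\alpha (X) \le 1/3 + 1/7 = 10/21$.

By the Noether--Fano inequality, it remains to show that $(X, \frac1n \mcM)$ is canonical for every movable linear system $\mcM \subset |nA|$.
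We use the standard exclusion methods of \cite{CPR00}.
Let $Z$ be a non-canonical center, and let $M_1, M_2 \in \mcM$ be general.

Suppose $\msp_w \in Z$.
By \cite{Kaw96}, we have $\ord_F (\mcM) > n/10$ for the exceptional divisor $F$ of the Kawamata blowup.
Consider the curves
\[
(x = z - \lambda y^3 = t - \mu y^7 = 0), \qquad \mu^3 + \lambda^7 = 0.
\]
They have degree $1/10$, and their proper transforms have intersection number $1$ with $F$.
So they all lie in the base locus of $\mcM$, which is impossible.

Suppose that $Z$ is a curve with $\msp_w \notin Z$.
Then $A \cdot Z \ge 1$ and $\mult_Z (\mcM) > n$.
This contradicts $A \cdot M_1 \cdot M_2 = n^2/10$.

Suppose that $Z$ is a point $\msp \ne \msp_w$.
A general hyperplane section germ $H$ through $\msp$ is smooth or of type $A_2$.
By inversion of adjunction, $(H, \frac1n \mcM|_H)$ is not lc at $\msp$.
Lemma~\ref{lem:dFEM} gives $\mult_{\msp} (M_1 \cdot M_2) > 4n^2/3$.
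However, $|10A|$ is base point free, since $x^{10}, y^{10}, zt, w$ have no common zero on $X$.
So a general member through $\msp$ contains no component of $M_1 \cdot M_2$, and $\mult_{\msp} (M_1 \cdot M_2) \le 10 n^2 (A^3) = n^2$.
This is a contradiction.
\end{proof}

\subsection{What is left}

Conjecture~\ref{conj} is not settled here for all Fano 3-folds.
We do not treat special members without a quasi-smooth elephant of Picard number $1$, non-quotient singularities, non-prime Fano 3-folds, or families without a normal elephant.
For the Calabi problem, the families violating \eqref{eq:bound} are also not covered.
An example is the family of degree $17/2$ in $\mbP (1^7, 2)$.
We do not expect \eqref{eq:bound} to be optimal.

\end{document}
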